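\documentclass[reqno,12pt]{amsart}

\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ddiv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\id}{id}
\newcommand\R{\mathbb R}
\newcommand\g{\mathfrak g}
\newcommand\s{\mathfrak s}
\newcommand\ssl{\mathfrak{sl}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Kazhdan's property for groups of diffeomorphisms]{Kazhdan's property for the contact group and the diffeomorphism group}
\author{Claude}
\date{Autonomous unpublished manuscript}

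\begin{abstract}
We show that the identity component of the diffeomorphism group of every closed manifold of dimension at least five has Kazhdan's property (T).
The same holds for the identity component of the contact group of every closed coorientable contact manifold of dimension at least nine.
In both cases there is a finite Kazhdan set.
The first result rests on a pair of commuting projective actions.
The second follows by comparing the contact group of a cosphere bundle with the diffeomorphism group of its base: in every unitary representation, the two groups have the same fixed vectors.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

A topological group has Kazhdan's property (T) if there are a compact subset $F$ and a number $\varepsilon>0$ with the following feature: a strongly continuous unitary representation has a non-zero fixed vector whenever some unit vector is moved less than $\varepsilon$ by every element of $F$.
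The basic example is $\SL_3(\R)$, see \cite{K67,BHV}.
This group acts on the two-sphere by projective transformations.
Letting the matrix depend on parameters, one obtains diffeomorphisms supported in any given open subset of a manifold of dimension at least three.
We will see that, if the dimension is not too small, these local actions force property (T) on the diffeomorphism group, and on the contact group too.

\subsection{Kazhdan groups of diffeomorphisms}

For a closed manifold $M$ we write $\Diff(M)$ for the group of diffeomorphisms, and for a closed contact manifold $(P,\xi)$ we write $\Diff(P,\xi)$ for the contact group.
Both carry the $C^\infty$-topology.
To our knowledge, it has been open whether the identity component of any such group, on a manifold of positive dimension, has property (T).
Our main result answers this for all manifolds outside a few low dimensions.

\begin{theorem}\label{T:main}
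Let $G$ be the identity component of one of the following groups:
\begin{enumerate}[(a)]
\item $\Diff(M)$, where $M$ is a closed manifold with $\dim M\geq5$;
\item $\Diff(P,\xi)$, where $(P,\xi)$ is a closed coorientable contact manifold with $\dim P\geq9$.
\end{enumerate}
Then there exist a finite subset $F\subseteq G$ and a constant $C$ such that
\begin{equation}\label{E:main}
\dist(v,\mathcal H^G)\leq C\max_{g\in F}\|\pi(g)v-v\|
\end{equation}
for every strongly continuous unitary representation $\pi$ of $G$ on a Hilbert space $\mathcal H$ and all $v\in\mathcal H$.
Here $\mathcal H^G$ denotes the space of fixed vectors.
In particular, $G$ has property (T).
\end{theorem}

No assumption is made on the fundamental group or on tightness, and the representations need not have smooth vectors.

\begin{corollary}\label{C:main}
In the situation of Theorem~\ref{T:main}, every continuous affine isometric action of $G$ on a Hilbert space has a fixed point.
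Moreover, the full group $\Diff(M)$, respectively $\Diff(P,\xi)$, has property (T) iff its discrete group of connected components has.
\end{corollary}

The first examples of Kazhdan groups which are not locally compact include the loop groups of $\SL_n(\mathbb C)$, $n\geq3$, due to Shalom \cite{S99}; see Cornulier \cite{C06} for more general current groups.
These results use bounded generation by elementary matrices.
Bekka \cite{B03} treated the unitary group of a Hilbert space, and Ibarluc\'ia \cite{I21} all Roelcke precompact Polish groups, extending work of Tsankov \cite{T12}.
The groups in Theorem~\ref{T:main} are not Roelcke precompact, since the logarithm of the bi-Lipschitz constant is an unbounded continuous length function.
They also have a large supply of unitary representations, see for instance \cite{VGG}.

Some restriction on the dimension is necessary.
The identity component of $\Diff(S^1)$ acts on an affine Hilbert space via the Liouville cocycle used by Navas \cite{N02}.
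This action has unbounded orbits, because diffeomorphisms distort cross ratios arbitrarily.
We do not settle the remaining dimensions, except for the two manifolds in Example~\ref{Ex:low}.

\subsection{Point transformations}

Our approach to the contact group uses point transformations, as in the work of Haller and Vizman \cite{HV}.
They pass to the symplectization, and study families of points in it which are parametrized by an auxiliary manifold, using two commuting actions.
For a projectivized cotangent bundle, contact vector fields become homogeneous functions on the cotangent bundle, and the vector fields on the base $Q$ become the fiberwise linear ones.
Comparing the resulting dual pairs, they find that $\Diff(Q)$ and the much larger contact group have locally the same orbits on an open set of weighted isotropic submanifolds, see \cite[Section~5]{HV}.

We prove a counterpart of this comparison for unitary representations.
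If $\dim Q\geq2$, then a vector which is fixed by the lifts of vector fields on $Q$ is fixed by all contact vector fields on the cosphere bundle, see Theorem~\ref{T:point}.
The reason is the homogeneity just mentioned: conjugation with a dilation of $Q$ slows down every translation invariant contact flow.
This theorem turns part (a) of Theorem~\ref{T:main} into a local statement on arbitrary contact manifolds.
We then propagate the latter along isotropic submanifolds, and use Giroux's open books \cite{G02} to reach all of $P$.

Part (a) in turn starts from two commuting actions of $\SL_3(\R)$ on $S^2\times S^2$, and from their parametrized versions.
The tools from representation theory are classical: the relative property (T) of $\R^2$ in $\SL_2\ltimes\R^2$, in the quantitative form going back to Burger \cite{Bu91} and Shalom \cite{S99}, and the Mautner phenomenon \cite{M57}.

\subsection{Structure of the paper}

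Section~\ref{S:rigid} introduces rigid subgroups and explains how rigidity extends across a submanifold.
Section~\ref{S:diff} treats the diffeomorphism group.
Section~\ref{S:point} contains the comparison for cosphere bundles.
In Section~\ref{S:contact} we deal with closed contact manifolds and complete the proof of Theorem~\ref{T:main}.

\section{Rigid subgroups}\label{S:rigid}

The arguments in this section apply to two situations at once.
In the \emph{smooth case}, $M$ is a manifold without boundary.
In the \emph{contact case}, $M$ also carries a cooriented contact structure, and all vector fields are understood to be contact.
Contact vector fields will be identified with their Hamiltonians, and cut-off functions are applied to the latter.

\subsection{Fixed vectors}

For an open subset $U\subseteq M$, let $\g(U)$ denote the Lie algebra of vector fields with compact support in $U$, and let $G(U)$ denote the group generated by their flows.
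Partitions of unity give $\g(U\cup V)=\g(U)+\g(V)$.
Convergence in $\g(M)$ and $G(M)$ means $C^\infty$-convergence with supports in a fixed compact set.
A \emph{representation} is a unitary representation $\pi$ of $G(M)$ which is strongly continuous with respect to this convergence.

For a vector $v$ in a representation we put
$$
d_v(g):=\|\pi(g)v-v\|,\qquad d_v(F):=\sup_{g\in F}d_v(g).
$$
The function $d_v$ is subadditive, symmetric, and bi-invariant under the stabilizer $G_v$ of $v$.
We also put
$$
\s(v):=\{X\in\g(M):\exp(tX)\in G_v\text{ for all }t\in\R\}.
$$

\begin{lemma}\label{L:lie}
The set $\s(v)$ is a $G_v$-invariant Lie subalgebra of $\g(M)$ which is closed under limits.
In particular, a vector fixed by $G(U)$ and $G(V)$ is fixed by $G(U\cup V)$.
\end{lemma}

\begin{proof}
Invariance is clear, and closedness follows from the continuity of $\exp$.
The Trotter formula $(\exp(X/k)\exp(Y/k))^k\to\exp(X+Y)$ holds in the $C^\infty$-topology, as one sees by applying the usual formula to the prolongations of $X$ and $Y$ to jet bundles.
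Hence $\s(v)$ is a linear subspace.
If it contains $X$ and $Y$, then it contains $(\exp(tX)^*Y-Y)/t$, and thus the limit $[X,Y]$.
\end{proof}

We need two versions of the Mautner phenomenon.

\begin{lemma}\label{L:mautner}
Let $X,Y\in\g(M)$.
\begin{enumerate}[(a)]
\item If $X\in\s(v)$ and $[X,[X,Y]]=0$, then $[X,Y]\in\s(v)$.
\item Put $g_\varepsilon:=\exp(\varepsilon Y)$.
Suppose that for each $\varepsilon\in(0,1]$ there is $k_\varepsilon\in G_v$ with $(g_\varepsilon^{-1}k_\varepsilon)_*X\in\s(v)$.
Then $X\in\s(v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a) we have $\exp(tX)^*Y=Y+t[X,Y]$.
Therefore, for all $s$,
$$
d_v\bigl(\exp(sY/t+s[X,Y])\bigr)=d_v\bigl(\exp(sY/t)\bigr),
$$
and we let $t\to\infty$.
In (b) we can write $\exp(tX)=k_\varepsilon^{-1}g_\varepsilon hg_\varepsilon^{-1}k_\varepsilon$ with $h\in G_v$.
Hence $d_v(\exp(tX))\leq2d_v(g_\varepsilon)$, and we let $\varepsilon\to0$.
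\end{proof}

\subsection{Permanence properties}

We call a subgroup $H\subseteq G(M)$ \emph{rigid} if there exist a finite set $F\subseteq G(M)$ and a constant $C$ such that
$$
d_v(H)\leq C\,d_v(F)
$$
for all vectors $v$ in all representations of $G(M)$.
This is a form of relative property (T); the set $F$ need not lie in $H$.
An open subset $U\subseteq M$ is called rigid if $G(U)$ is rigid.

The orthogonal projection of $v$ onto $\mathcal H^H$ is the element of minimal norm in the closed convex hull of the $H$-orbit of $v$.
Consequently,
\begin{equation}\label{E:dist}
\dist(v,\mathcal H^H)\leq d_v(H)\leq2\dist(v,\mathcal H^H).
\end{equation}

\begin{lemma}\label{L:perm}
The following assertions hold.
\begin{enumerate}[(a)]
\item A subgroup contained in a product $H_1\cdots H_r$ of rigid subgroups is rigid.
Conjugates of rigid subgroups are rigid.
\item Suppose $H$ and $N$ are rigid and $N$ normalizes $H$.
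Let $H'$ be a subgroup which, in every representation, fixes all vectors fixed by both $H$ and $N$.
Then $H'$ is rigid.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from the subadditivity of $d_v$; for a conjugate, add the conjugating element to $F$.
In (b), the product $HN$ is a subgroup, and it is rigid by (a).
Since $\mathcal H^{HN}\subseteq\mathcal H^{H'}$, the inequalities \eqref{E:dist} give $d_v(H')\leq2d_v(HN)$.
\end{proof}

\subsection{Extension across submanifolds}

Suppose $W\subseteq M$ is open and $\sigma$ is a closed submanifold of $W$ of positive codimension.
In the contact case we assume that $\sigma$ is isotropic.
Let $N(W,\sigma)$ denote the group generated by the flows of those fields in $\g(W)$ which vanish along $\sigma$.

\begin{lemma}\label{L:cross}
Every vector $v$ fixed by $N(W,\sigma)$ is fixed by $G(W)$.
\end{lemma}

\begin{proof}
We have $\g(W\setminus\sigma)\subseteq\s(v)$.
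By Lemma~\ref{L:lie}, it suffices to consider fields supported near a given point of $\sigma$.

In the smooth case, choose coordinates $(x,z)$ centered at this point, with $z\in\R$, such that $\sigma\subseteq\{z=0\}$, and put $E:=z\partial_z$.
In the contact case, choose Darboux coordinates $(x,y,z)$ with contact form $dz-y\cdot dx$ such that $\sigma\subseteq\{y=0,z=0\}$, see \cite[Section~2.5]{G08}.
Put $E:=y\cdot\partial_y+z\partial_z$, the contact field with Hamiltonian $z$.
Let $B_r$ denote the coordinate cube of half width $r$, with $r$ small.

Cutting off, we obtain $\tilde E,Y\in\g(W)$ which agree with $E$ and $r\partial_z$ on $B_{3r}$.
The field $\tilde E$ vanishes along $\sigma$; in the contact case this is because both $E$ and its Hamiltonian do.
Hence $k_\varepsilon:=\exp((\log\varepsilon)\tilde E)$ fixes $v$.
With $g_\varepsilon:=\exp(\varepsilon Y)$, the map $g_\varepsilon^{-1}k_\varepsilon$ sends $B_r$ into $B_{3r}\cap\{z<0\}$, and thus into $W\setminus\sigma$.
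Lemma~\ref{L:mautner}(b) gives $\g(B_r)\subseteq\s(v)$.
\end{proof}

\begin{proposition}\label{P:extend}
Let $\sigma$ be a closed submanifold of positive codimension in an open set $U$, isotropic in the contact case.
If $U\setminus\sigma$ is rigid and $\sigma$ has a rigid neighborhood, then $U$ is rigid.
\end{proposition}

\begin{proof}
Choose a rigid open set $W$ with $\sigma\subseteq W\subseteq U$.
The group $N(W,\sigma)$ is rigid and normalizes $G(U\setminus\sigma)$.
A vector fixed by both groups is fixed by $G(U)$, according to Lemmas~\ref{L:cross} and \ref{L:lie}.
Now apply Lemma~\ref{L:perm}(b).
\end{proof}

\section{The diffeomorphism group}\label{S:diff}

Throughout this section we are in the smooth case.
Our goal is to prove that relatively compact open sets are rigid in dimensions at least five, see Theorem~\ref{T:diff}.

\subsection{Two commuting projective actions}

The group $\SL_3(\R)$ acts on $S^2=(\R^3\setminus0)/\R_+$.
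We regard elements of $\ssl_3=\ssl_3(\R)$ as vector fields on $S^2$, and write $E_{ij}$ for the elementary matrices.
If $S^2\times S$ is an open subset of $M$, $f\in C_c^\infty(S)$ and $A\in\ssl_3$, then $fA\in\g(M)$.
Its time one map acts on $S^2\times\{s\}$ by the matrix $\exp(f(s)A)$.

\begin{lemma}\label{L:root}
The one parameter group generated by $fE_{13}$ is rigid.
\end{lemma}

\begin{proof}
Consider the homomorphism $\R^2\to G(M)$, $(a,b)\mapsto\exp(afE_{13}+bfE_{23})$.
Given a representation, let $\mathsf E$ be the spectral measure of its restriction to $\R^2$, and put $\mu(A):=\|\mathsf E(A)v\|$ for Borel subsets $A$ of the dual plane.

Choose $\chi\in C_c^\infty(S)$ with $\chi=1$ on $\supp f$, and let $F$ consist of the four elements $\exp(\pm3\chi E_{12})$ and $\exp(\pm3\chi E_{21})$.
They act on $\R^2$ by conjugation, and hence on the dual plane, through the four matrices
$$
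\begin{pmatrix}1&\pm3\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\\pm3&1\end{pmatrix}.
$$
Thus $|\mu(\gamma A)-\mu(A)|\leq\varepsilon:=d_v(F)$ for each of these matrices $\gamma$.

Partition the dual plane minus the origin into $A_1=\{|a|>|b|\}$ and $A_2=\{|a|\leq|b|,\,b\neq0\}$.
The first two matrices map $A_2$ onto disjoint subsets of $A_1$, and the other two map $A_1$ onto disjoint subsets of $A_2$.
Since $\mu^2$ is a measure,
$$
\mu(A_1)\geq\sqrt2\bigl(\mu(A_2)-\varepsilon\bigr),\qquad\mu(A_2)\geq\sqrt2\bigl(\mu(A_1)-\varepsilon\bigr).
$$
Adding these, we find $\mu(A_1)+\mu(A_2)\leq7\varepsilon$.
Hence $v$ is within $7\varepsilon$ of the $\R^2$-fixed vector $\mathsf E(\{0\})v$, and \eqref{E:dist} applies.
\end{proof}

For a function $h$ on $S^2$, let $X_h$ be its Hamiltonian vector field with respect to the round area form.
If $\ell$ is the restriction of a linear form, then $X_\ell\in\ssl_3$ generates a rotation.

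\begin{lemma}\label{L:sphere}
Let $\mathfrak a$ be a closed Lie subalgebra of $\mathfrak X(S^2)$ which contains $\ssl_3$ and the fields $g(\ell)X_\ell$, for all linear forms $\ell$ and all $g\in C^\infty(\R)$.
Then $\mathfrak a=\mathfrak X(S^2)$.
\end{lemma}

\begin{proof}
Powers of linear forms span the polynomials, which are dense in $C^\infty(S^2)$.
Hence $\mathfrak a$ contains all Hamiltonian fields, that is, the kernel of the divergence.
The divergence has a continuous right inverse on functions of mean zero.
It therefore suffices to show that $\ddiv(\mathfrak a)$ is dense among these functions.

For a symmetric $B\in\ssl_3$, the divergence of the corresponding field is $q_B(x)=-3\langle Bx,x\rangle$.
Moreover, $\ddiv[X_h,B]=X_hq_B=-X_{q_B}h$ for all $h\in C^\infty(S^2)$.
A distribution annihilating $\ddiv(\mathfrak a)$ is thus invariant under all the area preserving fields $X_{q_B}$.
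These span every tangent space, so the distribution is constant.
\end{proof}

\begin{proposition}\label{P:leaf}
Suppose $S^2\times S^2\times S$ is an open subset of $M$, and $D\subseteq S$ is open and relatively compact.
Consider the fields in $\g(S^2\times S^2\times D)$ which are tangent to the first factor.
Their flows generate a rigid subgroup.
\end{proposition}

\begin{proof}
Denote points by $(x,y,s)$.
For $\zeta\in\mathfrak X(S^2)$, write $\zeta^1$ and $\zeta^2$ for the corresponding fields on the two spheres.
Choose $\chi\in C_c^\infty(S)$ with $\chi=1$ on $D$.
The flows of $\chi E_{13}^1$ and $\chi E_{13}^2$ commute, and both are rigid by Lemma~\ref{L:root}.
Let $v$ be fixed by both, and put $\s:=\s(v)$.
By Lemma~\ref{L:perm}(b), it suffices to show that $\s$ contains the fields in the statement.
In what follows, $f=f(y,s)$ and $\varphi=\varphi(y,s)$ range over $C_c^\infty(S^2\times D)$.

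Suppose $\s$ contains $\chi'E_{ij}^1$, where $\chi'=\chi'(s)$ equals one on $\supp f$, and let $k\notin\{i,j\}$.
Lemma~\ref{L:mautner}(a), applied to $Y=fE_{jk}^1$ and $Y=fE_{ki}^1$, shows that $\s$ contains $fE_{ik}^1$ and $fE_{kj}^1$.
Starting from $(i,j)=(1,3)$, these moves reach all six pairs of distinct indices.
Taking brackets, we get $fA^1\in\s$ for all $f$ and all $A\in\ssl_3$.
By symmetry, $g(x,s)B^2\in\s$ for all $g\in C_c^\infty(S^2\times D)$ and $B\in\ssl_3$.

It follows that
$$
\mathfrak a:=\{\zeta\in\mathfrak X(S^2):\varphi\zeta^1\in\s\text{ for all }\varphi\}
$$
contains $\ssl_3$.
It is a closed Lie subalgebra, because $[\varphi\zeta^1,\chi'\eta^1]=\varphi[\zeta,\eta]^1$ if $\chi'\in C_c^\infty(D)$ equals one on $\supp\varphi$.
Given $f$, choose $\chi'\in C_c^\infty(D)$ equal to one on $\supp f$.
Since $X_\ell$ annihilates $g(\ell)$, the algebra $\s$ contains
$$
\bigl[\chi'g(\ell(x))B^2,fX_\ell^1\bigr]=(B^2f)\,g(\ell(x))X_\ell^1.
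$$
Every $\varphi$ is a finite sum of functions of the form $B^2f$.
Indeed, the Laplacian on $S^2$ is a sum of squares of rotations, which takes care of all $\varphi$ with mean zero in $y$.
The remaining functions are obtained from a non-zero symmetric $B$, because $\int Bq_B=-\int q_B^2\neq0$.
Hence $g(\ell)X_\ell\in\mathfrak a$, and $\mathfrak a=\mathfrak X(S^2)$ by Lemma~\ref{L:sphere}.
Finally, every field in the statement is a limit of finite sums of fields $\varphi\zeta^1$.
\end{proof}

\subsection{Rigid open sets}

We now add the missing directions one at a time.

\begin{lemma}\label{L:cube}
If $m:=\dim M\geq5$, then every point of $M$ has a rigid neighborhood.
\end{lemma}

\begin{proof}
The manifold $S^2\times S^2$ embeds in $S^2\times\R^3\subseteq\R^5$ as a two-sided hypersurface.
Hence $S^2\times S^2\times\R^{m-4}$ embeds as an open subset in each component of $M$.
As $G(M)$ is transitive on components, it suffices to find one non-empty rigid open set in the image.

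Let $D\subseteq\R^{m-4}$ be a ball, and choose a chart $\R^m\subseteq S^2\times S^2\times D$ in which $\partial_1$ is tangent to the first sphere.
By Proposition~\ref{P:leaf}, the flows of the fields $\varphi\partial_1$ with $\varphi\in C_c^\infty(\R^m)$ generate a rigid group.
Rotations of a large ball extend to elements of $G(\R^m)$.
Thus, for each $i$, the flows of the fields $\varphi\partial_i$ supported in $(-2,2)^m$ generate a rigid group $A_i$.

Put $I:=(-1,1)$.
Let $\mathfrak h_k$ consist of the fields $\sum_{i\leq k}\varphi_i\partial_i$ with $\varphi_i\in C_c^\infty(I^m)$, and let $H_k$ be the group generated by their flows.
We show by induction that $H_k$ is rigid; for $k=m$ this proves the lemma.
The case $k=1$ is clear.

Suppose $H_k$ is rigid, $k<m$, and write $t:=x_{k+1}$.
Fix a function $\chi$ of the other coordinates which is compactly supported in $(-2,2)^{m-1}$ and equals one on $I^{m-1}$.
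Let $N\subseteq A_{k+1}$ be generated by the flows of $\chi b(t)\partial_t$, where $b\in C_c^\infty(I)$.
On $I^m$, the elements of $N$ act by diffeomorphisms of the coordinate $t$ alone.
Hence $N$ preserves $\mathfrak h_k$ and normalizes $H_k$.
Let $v$ be fixed by $H_k$ and $N$.

Fix a point of $I^m$, translate it to the origin, and let $B_r$ denote the cube of half width $r$ around it, with $r$ small.
Choose $k_\varepsilon\in N$ which multiplies $t$ by $\varepsilon$ on $B_{3r}$.
Choose $Y\in\g(I^m)$ which equals $x_1\partial_t$ on $B_{3r}$, and put $g_\varepsilon:=\exp(\varepsilon Y)$.
Then $k_\varepsilon g_1=g_\varepsilon k_\varepsilon$ on $B_r$.
For $\varphi\in C_c^\infty(B_r)$, the field
$$
X:=(g_1)_*(\varphi\partial_1)=(\varphi\circ g_1^{-1})(\partial_1+\partial_t)
$$
therefore satisfies $(g_\varepsilon^{-1}k_\varepsilon)_*X=(k_\varepsilon)_*(\varphi\partial_1)\in\mathfrak h_k$.
Lemma~\ref{L:mautner}(b) gives $X\in\s(v)$.
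Subtracting an element of $\mathfrak h_k$, we see that $\s(v)$ contains all multiples of $\partial_t$ supported near the given point.
Thus $\mathfrak h_{k+1}\subseteq\s(v)$, and $H_{k+1}$ is rigid by Lemma~\ref{L:perm}(b).
\end{proof}

\begin{theorem}\label{T:diff}
If $\dim M\geq5$, then every relatively compact open subset $U\subseteq M$ is rigid.
\end{theorem}

\begin{proof}
Choose a smooth triangulation of $M$ so fine that each closed simplex meeting $\bar U$ lies in a rigid open set, see Lemma~\ref{L:cube}.
List the corresponding open simplices $\sigma_1,\dots,\sigma_r$ in order of non-increasing dimension.
Then each $U_j:=\sigma_1\cup\dots\cup\sigma_j$ is open, $\sigma_j$ is a closed submanifold of $U_j$, and $U\subseteq U_r$.
The top dimensional simplices are disjoint rigid open sets, so their union is rigid by Lemma~\ref{L:perm}(a).
The other simplices can be added one by one using Proposition~\ref{P:extend}.
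\end{proof}

\section{Comparison with the contact group}\label{S:point}

Let $Q$ be a manifold, and let $p\colon S^*Q=(T^*Q\setminus Q)/\R_+\to Q$ be its cosphere bundle.
The symplectization of $S^*Q$ is $T^*Q\setminus Q$.
As in \cite[Section~5]{HV}, we regard contact vector fields as functions on $T^*Q\setminus Q$ which are positively homogeneous of degree one.
The lifts of vector fields on $Q$ are the fiberwise linear functions.

Suppose $S^*Q$ is an open subset of a cooriented contact manifold $P$.
Since $p$ is proper, lifting and extending by the identity gives a continuous homomorphism
$$
\lambda\colon G(Q)\to G(P).
$$
Here $G(Q)$ refers to the smooth case and $G(P)$ to the contact case.
Representations pull back along $\lambda$, so $\lambda$ maps rigid subgroups to rigid subgroups.

\begin{theorem}\label{T:point}
Suppose $m:=\dim Q\geq2$.
In any representation of $G(P)$, every vector fixed by $\lambda(G(Q))$ is fixed by $G(S^*Q)$.
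\end{theorem}

\begin{proof}
Let $v$ be such a vector and put $\s:=\s(v)$.
We work in a chart $\R^m\subseteq Q$, with cotangent coordinates $(x,\beta)$ and unit ball $B$.
It suffices to show that $\s$ contains all contact fields supported near a given point of $S^*B$.

\emph{Step 1: Rescaling.}
Let $F(\beta)$ be smooth on $\R^m\setminus0$ and homogeneous of degree one, with $|\nabla F|\leq1$.
Let $g_\varepsilon$ be the flow of $\chi(x)F(\beta)$, where $\chi\in C_c^\infty(\R^m)$ equals one on $3B$.
Let $k_\varepsilon$ be the lift of an element of $G(Q)$ which is multiplication by $\varepsilon$ on $2B$.
For $x\in B$ and $0<\varepsilon\leq1$ we have
$$
k_\varepsilon g_1(x,\beta)=\bigl(\varepsilon x+\varepsilon\nabla F(\beta),\beta/\varepsilon\bigr)=g_\varepsilon k_\varepsilon(x,\beta),
$$
since $\nabla F$ is homogeneous of degree zero.
Let $X_0$ be the field with Hamiltonian $\varphi(x)\beta_i$, where $\varphi\in C_c^\infty(B)$.
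Then $X:=(g_1)_*X_0$ satisfies $(g_\varepsilon^{-1}k_\varepsilon)_*X=(k_\varepsilon)_*X_0$, which is the lift of a vector field on $Q$.
By Lemma~\ref{L:mautner}(b), the algebra $\s$ contains the Hamiltonian of $X$, namely $\varphi(x-\nabla F(\beta))\beta_i$.
Replacing $F$ by $\tau F$ and differentiating at $\tau=0$, we get
\begin{equation}\label{E:bracket}
\beta_i\,\nabla F(\beta)\cdot\nabla\varphi(x)\in\s.
\end{equation}
By linearity, the bound on $\nabla F$ can now be dropped.

\emph{Step 2: Germs.}
Let $h(\beta)$ be homogeneous of degree zero.
Use \eqref{E:bracket} with $F=h\beta_j$, and subtract the same expression with $i$ and $j$ interchanged.
This gives $h(\beta)(\beta_i\partial_j\varphi-\beta_j\partial_i\varphi)\in\s$.
Identify Hamiltonians with functions on $B\times S^{m-1}$, and put $\mathcal D_{ij}:=\beta_i\partial_{x_j}-\beta_j\partial_{x_i}$.
The products $\varphi(x)h(\beta)$ span a dense subspace, so
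$$
\mathcal D_{ij}\Psi\in\s\qquad\text{for all }\Psi\in C_c^\infty(B\times S^{m-1}).
$$
Since $m\geq2$, some $\mathcal D_{ij}$ is non-zero at the given point.
We may solve $\mathcal D_{ij}\Psi=H$ in a flow box and cut off $\Psi$.
Consequently, each neighborhood $W$ of the point contains a smaller neighborhood $W'$ such that every contact field on $W$ agrees on $W'$ with an element of $\s\cap\g(W)$.

\emph{Step 3: Brackets.}
Take a Darboux chart $W$ around the point, and apply Step~2 twice to obtain $W\supseteq W'\supseteq W''$.
Let $H$ be a contact field on $W$ and let $K\in\g(W'')$.
Choose $\tilde H\in\s\cap\g(W')$ which agrees with $H$ on $W''$, and $\tilde K\in\s$ which agrees with $K$ on $W'$.
Then
$$
[H,K]=[\tilde H,K]=[\tilde H,\tilde K]\in\s.
$$
It remains to see that these brackets span $\g(W'')$.
In Darboux coordinates $(q,y,z)\in\R^n\times\R^n\times\R$, with contact form $dz-y\cdot dq$, the bracket of Hamiltonians satisfies
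$$
\{1,K\}=K_z,\qquad\{q_j,K\}=K_{y_j}+(q_jK)_z,\qquad\{z,K\}=y\cdot K_y+zK_z-K.
$$
Thus the span contains all derivatives with respect to $z$ and $y_j$ of functions in $C_c^\infty(W'')$.
It then also contains
$$
\sum_j(y_jK)_{y_j}+(zK)_z-\{z,K\}=(n+2)K.\qedhere
$$
\end{proof}

\begin{example}\label{Ex:low}
Let $Q=S^2\times S^2$.
The proof of Proposition~\ref{P:leaf}, with $S$ a point, shows that a vector fixed by the flows of $E^1_{13}$ and $E_{13}^2$ is fixed by all fields tangent to either factor.
Hence $G(Q)$ is rigid.
By Theorem~\ref{T:point}, so is $G(S^*Q)$.
The conclusion of Theorem~\ref{T:main} therefore also holds for this $4$-manifold and for this contact $7$-manifold.
\end{example}

\section{Closed contact manifolds}\label{S:contact}

In this section $(P,\xi)$ is a closed cooriented contact manifold of dimension $2n+1$, with $n\geq4$.
We first construct rigid neighborhoods of isotropic subsets, and then fill in their complement.

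\subsection{Neighborhoods of isotropic submanifolds}

Equip $\R^{2n+1}$ with the contact form $dz-y\cdot dx$.
For $c\in\R^n$ and $(u,s)\in(\R^n\times\R)\setminus0$, put
$$
\Psi(c,u,s):=\bigl(c-2su,\,-u,\,2s|u|^2+\tfrac23s^3\bigr),\qquad t:=|u|^2+s^2.
$$
The last component has derivative $2t>0$ with respect to $s$, so $\Psi$ is an open embedding.
A direct computation gives
$$
\Psi^*(dz-y\cdot dx)=u\cdot dc+s\,dt.
$$
The right hand side is the canonical $1$-form of $T^*(\R^n\times\R_+)$, restricted to the hypersurface $|u|^2+s^2=t$.
Hence $\Psi$ is a contact embedding of $S^*(\R^n\times\R_+)$.

For $\eta>0$, let $\iota_\eta$ denote $\Psi$ followed by the translation $z\mapsto z-\frac23\eta^{3/2}$.
This embedding has the following two properties.
\begin{enumerate}[(i)]
\item The point $(c,0,0)$ lies in the image of the fiber over $(c,\eta)$.
\item For $t<3\eta$, the image of the fiber over $(c,t)$ is contained in a ball around $(c,0,0)$ whose radius tends to zero with $\eta$, uniformly in $c$ and $t$.
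\end{enumerate}
Thus a Legendrian plane is covered by a cosphere bundle with arbitrarily small fibers.

\begin{lemma}\label{L:attach}
Suppose the compact set $K\subseteq P$ has a rigid neighborhood.
Let $C$ be a compact subset of the Legendrian submanifold $\Lambda=\{y=0,z=0\}$ in a Darboux chart of $P$.
Then $K\cup C$ has a rigid neighborhood.
\end{lemma}

\begin{proof}
Let $U\supseteq K$ be a rigid open set, and regard $\Lambda$ as an open subset of $\R^n$.
We may assume $C\not\subseteq U$.
Choose open sets $O\Subset O'\Subset\Lambda$ with $C\setminus U\subseteq O$ and $\bar O\cap K=\emptyset$.
The compact sets $\bar O\setminus U$ and $C\setminus O$ are disjoint.
Hence there is a compact domain $T\subseteq\R^n$ with smooth boundary such that
$$
\bar O\setminus U\subseteq\operatorname{int}T,\qquad T\cap(C\setminus O)=\emptyset.
$$
Put $J:=(\eta/2,2\eta)$, $Q:=O\times J$ and $Q':=O'\times(0,3\eta)$.
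By (ii), we can choose $\eta$ so small that $\iota_\eta$ maps $S^*Q'$ into the Darboux chart and, suppressing $\iota_\eta$ from the notation,
\begin{equation}\label{E:small}
p^{-1}(\bar Q)\cap K=\emptyset,\qquad p^{-1}\bigl((\bar O\setminus\operatorname{int}T)\times\bar J\bigr)\subseteq U.
\end{equation}

Consider the open sets
$$
V:=S^*Q,\qquad U':=U\setminus p^{-1}\bigl((T\cap\bar O)\times\bar J\bigr).
$$
From \eqref{E:small} we obtain $K\subseteq U'$ and
\begin{equation}\label{E:saturated}
U'\cap V=p^{-1}\bigl((O\setminus T)\times J\bigr).
\end{equation}
By (i), we have $C\cap O\subseteq V$ and $C\setminus O\subseteq U'$.
It therefore suffices to prove that $U'\cup V$ is rigid.

Let $\sigma:=(\partial T\cap O)\times J$, a closed hypersurface in $Q$, and put $N:=\lambda(N(Q,\sigma))$.
Since $\dim Q'=n+1\geq5$ and $Q\Subset Q'$, the group $N$ is rigid by Theorem~\ref{T:diff}.
It is supported in $V$, and it preserves the set \eqref{E:saturated} because $N(Q,\sigma)$ preserves both sides of $\sigma$.
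Hence $N$ normalizes the rigid group $G(U')$.

A vector fixed by $N$ is fixed by $\lambda(G(Q))$, by Lemma~\ref{L:cross} applied to the pull back representation.
It is then fixed by $G(V)$, by Theorem~\ref{T:point}.
If it is fixed by $G(U')$ too, then it is fixed by $G(U'\cup V)$.
Lemma~\ref{L:perm}(b) completes the proof.
\end{proof}

\begin{proposition}\label{P:skeleton}
Let $\emptyset=L_0\subseteq L_1\subseteq\dots\subseteq L_r$ be compact subsets of $P$ such that each $L_j\setminus L_{j-1}$ is an embedded isotropic submanifold.
Then $L_r$ has a rigid neighborhood.
\end{proposition}

\begin{proof}
Suppose $L_{j-1}$ has a rigid neighborhood $U$, and choose an open set $U_0$ with $L_{j-1}\subseteq U_0\Subset U$.
Then $L_j\setminus U_0$ is a compact subset of an isotropic submanifold.
It is thus covered by finitely many sets $C$ as in Lemma~\ref{L:attach}.
Applying this lemma repeatedly, starting from $K=\bar U_0$, we obtain a rigid neighborhood of $L_j$.
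\end{proof}

\subsection{Passing to the whole manifold}

We will use Giroux's theorem that every closed cooriented contact manifold is supported by an open book with Weinstein pages \cite[Theorem~10]{G02}; see also \cite{HH}.
It is convenient to state it in terms of convex contact structures, as developed by Sackel \cite{Sa}.

\begin{theorem}[Giroux]\label{T:giroux}
There exist a Morse function $f$ on $P$ and a contact vector field $X$ with the following properties.
\begin{enumerate}[(a)]
\item The critical values of $f$ are distinct and non-zero.
\item The zeros of $X$ are hyperbolic and coincide with the critical points of $f$.
Elsewhere, $X\cdot f>0$.
\item The stable manifolds of the zeros in $\{f<0\}$ and the unstable manifolds of the zeros in $\{f>0\}$ are isotropic.
\end{enumerate}
\end{theorem}

Here $\{f\leq0\}$ and $\{f\geq0\}$ are the two halves of the open book.
Each is a thickened page, and the isotropic submanifolds in (c) form the skeleta of two opposite pages.

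\begin{theorem}\label{T:contact}
If $\dim P\geq9$, then $P$ is rigid.
\end{theorem}

\begin{proof}
Let $\phi_t$ be the flow of $X$, and choose $\delta>0$ such that $[-\delta,\delta]$ contains no critical value.
Let $L_-$ and $L_+$ denote the unions of the stable, respectively unstable, manifolds in Theorem~\ref{T:giroux}(c).
Then
$$
L_-=\bigcap_{t\geq0}\phi_{-t}(\{f\leq\delta\}),\qquad L_+=\bigcap_{t\geq0}\phi_t(\{f\geq-\delta\})=\bigcap_{t\geq0}\phi_t(\{f\geq0\}).
$$
Filtering these sets by critical values, we see from Proposition~\ref{P:skeleton} that both have rigid neighborhoods.
The flow carries $U_-:=\{f<\delta\}$ and $U_+:=\{f>-\delta\}$ into these neighborhoods.
Hence $U_-$ and $U_+$ are rigid by Lemma~\ref{L:perm}(a).

We next show that $P\setminus L_+$ is rigid, by compressing supports, cf.\ \cite{BIP}.
Cut off $X$ to a field in $\g(U_+)$ which agrees with $X$ on $\{f\geq0\}$, and let $h_t$ be its flow.
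For $t\geq0$ we have $h_t=\phi_t$ on the forward invariant set $\{f\geq0\}$.
Each $g\in G(P\setminus L_+)$ is a product of flows supported in a common compact set $A\subseteq P\setminus L_+$.
For large $t$, this set is disjoint from $h_t(\{f\geq0\})$, whence $h_t^{-1}gh_t\in G(U_-)$.
Therefore
$$
G(P\setminus L_+)\subseteq G(U_+)\,G(U_-)\,G(U_+),
$$
and the claim follows from Lemma~\ref{L:perm}(a).

Finally, let $\sigma_1,\dots,\sigma_r$ be the unstable manifolds forming $L_+$, ordered by increasing critical value.
The sets $Z_j:=\sigma_{j+1}\cup\dots\cup\sigma_r$ are closed, $Z_0=L_+$, and $Z_r=\emptyset$.
Moreover, $\sigma_j$ is a closed isotropic submanifold of $P\setminus Z_j$, with complement $P\setminus Z_{j-1}$, and it lies in the rigid set $U_+$.
By Proposition~\ref{P:extend} and induction, each $P\setminus Z_j$ is rigid.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
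Every element of $G$ is the time one map of a time dependent (contact) vector field, and hence a $C^\infty$-limit of products of autonomous flows.
Thus $G(M)$, respectively $G(P)$, is dense in $G$, and has the same fixed vectors in every strongly continuous unitary representation.
This subgroup is rigid by Theorems~\ref{T:diff} and \ref{T:contact}.
The estimate \eqref{E:main} now follows from \eqref{E:dist}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
The fixed point property follows from property (T) by Delorme's theorem, which holds for all topological groups, see \cite[Theorem~2.12.4]{BHV}.
Let $\hat G$ denote the full group.
Property (T) passes from $\hat G$ to its quotient $\hat G/G$.
Conversely, suppose $F'\subseteq\hat G$ is a finite set which projects onto a Kazhdan set for $\hat G/G$.
By \eqref{E:main}, a unit vector almost fixed by $F\cup F'$ is close to a vector in $\mathcal H^G$, and the latter is almost fixed by $F'$.
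Since $\hat G$ acts on $\mathcal H^G$ through $\hat G/G$, there is a non-zero fixed vector.
\end{proof}

\begin{remark}
Only representations which are continuous for the $C^\infty$-topology enter Theorem~\ref{T:main}.
We do not claim that the group generated by $F$ has property (T) as a discrete group.
\end{remark}

\begin{thebibliography}{99}

\bibitem{B03}
M.~B.~Bekka, \emph{Kazhdan's property (T) for the unitary group of a separable Hilbert space}, Geom. Funct. Anal. \textbf{13} (2003), 509--520.

\bibitem{BHV}
B.~Bekka, P.~de la Harpe and A.~Valette, \emph{Kazhdan's Property (T)}, Cambridge University Press, 2008.

\bibitem{BIP}
D.~Burago, S.~Ivanov and L.~Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. \textbf{52} (2008), 221--250.

\bibitem{Bu91}
M.~Burger, \emph{Kazhdan constants for $\SL(3,\mathbb Z)$}, J. Reine Angew. Math. \textbf{413} (1991), 36--67.

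\bibitem{C06}
Y.~de Cornulier, \emph{Kazhdan property for spaces of continuous functions}, Bull. Belg. Math. Soc. Simon Stevin \textbf{13} (2006), 899--902.

\bibitem{G08}
H.~Geiges, \emph{An Introduction to Contact Topology}, Cambridge University Press, 2008.

\bibitem{G02}
E.~Giroux, \emph{G\'eom\'etrie de contact: de la dimension trois vers les dimensions sup\'erieures}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 405--414.

\bibitem{HV}
S.~Haller and C.~Vizman, \emph{A dual pair for the contact group}, arXiv preprint, September 2019.

\bibitem{HH}
K.~Honda and Y.~Huang, \emph{Convex hypersurface theory in contact topology}, arXiv:1907.06025.

\bibitem{I21}
T.~Ibarluc\'ia, \emph{Infinite-dimensional Polish groups and Property (T)}, Invent. Math. \textbf{223} (2021), 725--757.

\bibitem{K67}
D.~A.~Kazhdan, \emph{Connection of the dual space of a group with the structure of its closed subgroups}, Funct. Anal. Appl. \textbf{1} (1967), 63--65.

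\bibitem{M57}
F.~I.~Mautner, \emph{Geodesic flows on symmetric Riemann spaces}, Ann. of Math. \textbf{65} (1957), 416--431.

\bibitem{N02}
A.~Navas, \emph{Actions de groupes de Kazhdan sur le cercle}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 749--758.

\bibitem{Sa}
K.~Sackel, \emph{Getting a handle on contact manifolds}, arXiv:1905.11965.

\bibitem{S99}
Y.~Shalom, \emph{Bounded generation and Kazhdan's property (T)}, Publ. Math. IH\'ES \textbf{90} (1999), 145--168.

\bibitem{T12}
T.~Tsankov, \emph{Unitary representations of oligomorphic groups}, Geom. Funct. Anal. \textbf{22} (2012), 528--555.

\bibitem{VGG}
A.~M.~Vershik, I.~M.~Gelfand and M.~I.~Graev, \emph{Representations of the group of diffeomorphisms}, Russian Math. Surveys \textbf{30} (1975), no.~6, 1--50.

\end{thebibliography}

\end{document}
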